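\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Isog}{\mathrm{Isog}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Perfd}{\mathrm{Perfd}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\spe}{\mathrm{sp}}
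\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{A fibrewise criterion for projectivity of perfectoid moduli problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a sheaf on perfectoid rings, whose generic fibre is a rigid space and whose special fibre is a perfect scheme, is a $p$-adic formal scheme of finite type. In particular, it is projective as soon as one line bundle is ample on both fibres. Using the determinant on the Witt vector affine Grassmannian, we deduce that isogenies of Breuil--Kisin--Fargues modules of arbitrary weights have projective moduli spaces, and that every proper rigid subvariety of a Schubert cell in the $\BdR$-affine Grassmannian extends to a projective scheme inside the integral Grassmannian.
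\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and goals}
Let $\calO$ be a complete discrete valuation ring with fraction field $K$ of characteristic $0$ and perfect residue field $k$ of characteristic $p$. Many moduli problems of $p$-adic Hodge theory concern modules over $\Ainf(R)=W(R^\flat)$, and so make sense only for perfectoid $\calO$-algebras $R$. Our goal is to decide when such a functor is a formal scheme of finite type, or a projective scheme, over $\calO$.

The two fibres are often accessible. In characteristic $p$, one is looking at lattices over $W(R)$ for perfect $R$. These form perfect algebraic spaces by the work of Zhu, \cite{Zhu}, and Bhatt--Scholze, \cite{BS17}, showed that they form perfections of projective varieties, polarized by a determinant line bundle. In characteristic $0$, a period map or an \'etale realization frequently identifies the functor with a rigid space.

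The difficulty is to join the fibres. Perfectoid rings are reduced, so there is no deformation theory to which Artin's axioms could be applied. There is also an actual obstruction: no formal scheme has generic fibre $\P^1_K$ and special fibre a point. For the local models of Scholze--Weinstein, \cite[Conjecture 21.4.1]{SW}, representability was proved by Ansch\"utz--Gleason--Louren\c{c}o--Richarz, \cite{AGLR}, through a comparison with a scheme constructed beforehand by group theory. For most moduli problems, no such candidate is at hand.

\subsection{Results}
Let $F$ be a sheaf for the $p$-complete arc-topology on perfectoid $\calO$-algebras. Say that $F$ has \emph{representable fibres} if its restriction to perfect $k$-algebras is the perfection $Z$ of a separated $k$-scheme of finite type, and its restriction to products of valuation rings of characteristic $0$ is given by a quasicompact separated rigid space $Y$; see \S\ref{sec:sheaves} for the precise definitions. For an open $U\subset Z$, the points of $F$ that reduce into $U$ form a subsheaf $F_U$. Its generic fibre turns out to be a quasicompact open $Y_U\subset Y$, the \emph{tube} of $U$. Finally, call a line bundle on a rigid space \emph{formally ample} if some positive power extends to a line bundle on a formal model that is ample on the special fibre. Our main theorem is the following.

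\begin{theorem}\label{thm:main}
Let $F$ be a sheaf with representable fibres $Y$ and $Z$. The following are equivalent.
\begin{enumerate}
\item[{\rm (i)}] $F$ is represented by a separated $p$-adic formal scheme of finite type over $\calO$, with generic fibre $Y$.
\item[{\rm (ii)}] $Z$ is covered by opens whose tubes are affinoid.
\item[{\rm (iii)}] $Z$ is covered by opens $U$ such that $F_U$ carries a line bundle whose generic fibre is a formally ample line bundle on $Y_U$.
\end{enumerate}
\end{theorem}

Condition (iii) asks for no positivity on the special fibre, and for no sections at all. In the proper case, one gets the same criterion for projectivity that holds for schemes.

\begin{theorem}\label{thm:proj}
A sheaf $F$ is represented by a projective $\calO$-scheme if and only if it has representable proper fibres and carries a line bundle that restricts to an ample line bundle on each of them.
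\end{theorem}

We apply this to two moduli problems of lattices. In both, the line bundle is built from the determinant of \cite{BS17}. The first concerns isogenies. Those of a $p$-divisible group are parametrized by a projective scheme, since their kernels are finite flat subgroup schemes, cf.\ \cite[\S 2]{RZ}. In higher weights, $p$-divisible groups are replaced by Breuil--Kisin--Fargues modules, such as the prismatic cohomology of a smooth proper family, and this argument is no longer available.

\begin{theorem}\label{thm:isog}
Let $S$ be a separated $p$-adic formal scheme of finite type over $\calO$, and let $M$ be a Breuil--Kisin--Fargues module of height $\leq h$ on $S$. For every $a\geq 0$, the functor parametrizing Breuil--Kisin--Fargues submodules $p^aM\subset M'\subset M$ of height $\leq h$ is represented by a projective formal $S$-scheme, whose generic fibre is finite \'etale over $S_\eta$.
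\end{theorem}

There is no restriction on $h$, on $p$, or on the singularities of $S$. Over a point of characteristic $p$, one gets a bounded part of a union of affine Deligne--Lusztig varieties.

The second problem concerns the integral affine Grassmannian $\Gr_\calG$ of a parahoric group scheme $\calG$ over $\Z_p$, \cite[Lectures 20, 21]{SW}. This is a $v$-sheaf over $\Spd(\calO)$ whose generic fibre is the $\BdR$-affine Grassmannian, and whose special fibre is a Witt vector affine flag variety.

\begin{theorem}\label{thm:closure}
Let $Y$ be a proper seminormal rigid space over $K$, with a map $\iota$ from $Y^\diamondsuit$ to a Schubert cell of the generic fibre of $\Gr_\calG$ that is injective on geometric points. Then there is a flat projective $\calO$-scheme $X$ with generic fibre $Y$ such that $\iota$ extends to a closed immersion $X^\diamondsuit\hookrightarrow \Gr_\calG$.
\end{theorem}

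A minuscule cell is itself a flag variety. In this case, Theorem \ref{thm:closure} is the representability statement of \cite[Theorem 1.2]{AGLR}, and we obtain a proof that makes no use of equal characteristic loop groups. The other cells contain many more varieties; in fact, every smooth projective variety occurs (Example \ref{ex:Gauss}).

Let us describe the proof of Theorem \ref{thm:main}. The sheaf $F$ is determined by $Y$, $Z$ and a specialization map. Using the $v$-descent of \cite{BS17}, we show that this map comes from a proper morphism $f:\ov{\fY}\to Z$, where $\ov\fY$ is the perfect special fibre of a sufficiently fine formal model $\fY$ of $Y$. It remains to contract $\fY$ along $f$. For this, we show that a power of the line bundle in (iii) is defined on $\fY$. It is trivial on the fibres of $f$, and it agrees on $Y$ with an ample line bundle. The difference of the two is a vertical divisor that is negative on the fibres of $f$, which is what a contraction requires.

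Several of the ingredients are due to others. Triples consisting of the two fibres and a specialization map were introduced by Louren\c{c}o, \cite{Lou}, cf.\ \cite[\S 18.4]{SW}, and developed in Gleason's theory of kimberlites, \cite{Gle}, from which we also take the use of products of valuation rings. The results of \cite{Lou} and \cite[Theorem 1.4]{AGLR} say that suitable objects are determined by their triples; our concern is which triples occur. Contracting a negative divisor goes back to Artin, \cite{Art}, and we lift sections by taking $p$-th powers as in the work of Keel, \cite{Keel}, and Witaszek, \cite{Wit}. The closest earlier result is a theorem of Takaya, \cite{Tak}. He proves representability for certain $v$-sheaves whose generic fibre is finite \'etale over that of a base admitting a ``good'' perfectoid cover, such as a smooth base, assuming representability over that cover, and applies this to parahoric level structures.

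\begin{remark}\label{rmk:scope}
Our results are confined to $p$-adic formal schemes of finite type, whereas \cite{Tak} also treats some bases that are not $p$-adic. Moreover, perfectoid rings do not detect universal homeomorphisms of the special fibre. Thus we prove nothing about reducedness of special fibres, and we do not obtain the natural finite type structure on the Witt vector affine Grassmannian that is asked for in \cite{BS17}.
\end{remark}

\subsection{Outline}
In \S\ref{sec:sheaves}, we reduce sheaves to triples. In \S\ref{sec:descent}, we descend the specialization map and line bundles to a formal model. The contraction is carried out in \S\ref{sec:contraction}, where Theorems \ref{thm:main} and \ref{thm:proj} are proved. Theorem \ref{thm:isog} is the subject of \S\ref{sec:isog}, and Theorem \ref{thm:closure} that of \S\ref{sec:closure}.

\section{Sheaves on perfectoid rings}\label{sec:sheaves}

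In this section, we explain how to recover a sheaf from its two fibres.

\begin{notation}
A \emph{formal scheme} is a separated $p$-adic formal scheme of finite type over $\calO$, not necessarily flat. A morphism of formal schemes is \emph{projective} if it is proper and there is a line bundle that is relatively ample on the special fibre. A \emph{rigid space} is a quasicompact separated adic space of finite type over $K$. A \emph{perfect variety} is the perfection of a separated $k$-scheme of finite type. For a formal scheme $X$, we write $X_\eta$ for the generic fibre and $\ov X=(X_k)_\perf$; for an $\calO$-algebra $R$, we write $\ov R=(R/p)_\perf$. The letter $q$ always denotes a power of $p$.
\end{notation}

Let $\Perfd$ be the category of perfectoid $\calO$-algebras in the sense of \cite[\S 3]{BMS}, with a cardinal cutoff as in \cite[Remark 3.3]{BS17}. It contains all perfect $k$-algebras. We write $\xi$ for a generator of the kernel of $\Ainf(R)\to R$; it is a nonzerodivisor. A map $R\to R'$ is a \emph{cover} if every map from $R$ to a $p$-complete valuation ring of rank $\leq 1$ extends to $R'$, after an extension of the valuation ring. A \emph{sheaf} is a functor $F$ from $\Perfd$ to sets that preserves finite products, and such that $F(R)$ is the equalizer of $F(R')\rightrightarrows F(R'\widehat\otimes_R R')$ for every cover. We need the following descent results.

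\begin{theorem}\label{thm:cited}
\begin{enumerate}
\item[{\rm (i)}] The functor $R\mapsto R$ is a sheaf, \cite[Proposition 8.10]{BS22}.
\item[{\rm (ii)}] Finite projective $\Ainf(R)$-modules satisfy effective descent along covers, \cite{Ito1}, \cite[\S 5.6]{Ito2}.
\item[{\rm (iii)}] Morphisms of perfect qcqs schemes satisfy descent along $v$-covers, \cite[Remark 4.2]{BS17}, and more generally along arc-covers, \cite[Theorem 5.16]{BM}.
\end{enumerate}
\end{theorem}

It follows that $X(R)=\Hom_\calO(\Spf(R),X)$ is a sheaf for any formal scheme $X$. Indeed, given a point of $X(R')$ with equal pullbacks, its reduction descends to $\ov R$ by (iii). One may then localize on $\Spf(R)$ to assume that $X$ is affine, and apply (i).

In characteristic $0$, it is enough to evaluate sheaves on the following rings.

\begin{definition}
A \emph{test ring} is a product $R=\prod_{i\in I}C_i^+$, where each $C_i$ is a complete algebraically closed extension of $K$, and $C_i^+\subset C_i$ is an open and bounded valuation subring containing $\calO$. Test rings form a full subcategory of $\Perfd$. For a rigid space $Y$, we set $Y(R)=\Hom(\Spa(R[\frac 1p],R),Y)$.
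\end{definition}

\begin{lemma}\label{lem:test}
Let $R=\prod_{i\in I}C_i^+$ be a test ring.
\begin{enumerate}
\item[{\rm (i)}] Finitely generated ideals of $R$ are principal and projective, and the local rings of $R$ are valuation rings.
\item[{\rm (ii)}] For any formal scheme $X$, one has $X(R)=\prod_iX(C_i^+)=X_\eta(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $r_1,\ldots,r_m\in R$, one can partition $I$ into $m$ subsets such that $r_j$ divides all of $r_1,\ldots,r_m$ on the $j$-th subset. Also, the annihilator of any element is generated by an idempotent. This gives (i). Applying the same observation to standard covers shows that any open cover of $\Spf(R)$, or of $\Spa(R[\frac 1p],R)$, is refined by a finite partition of $I$. It also shows that a quasicompact open of $\Spf(R)$ containing all $\Spf(C_i^+)$ is the whole space. This reduces (ii) to the case $X=\Spf(A)$, where all three sets are $\Hom_\calO(A,R)$.
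\end{proof}

Fix a formal scheme $S$; the case $S=\Spf(\calO)$ suffices for Theorems \ref{thm:main} and \ref{thm:proj}.

\begin{definition}\label{def:triple}
A \emph{triple} over $S$ consists of a rigid space $Y$ over $S_\eta$, a perfect variety $Z$ over $\ov S$, and maps $\spe:Y(R)\to Z(\ov R)$ lying over $S(R)\to \ov S(\ov R)$ and functorial in the test ring $R$, subject to one condition. For any $C^+$, let $\kappa=\ov{\calO_C}$ be the residue field of $C$, and let $\kappa^+=\ov{C^+}\subset\kappa$. Then the map
\begin{equation}\label{eq:excision}
Y(C^+)\to Y(\calO_C)\times_{Z(\kappa)}Z(\kappa^+)
\end{equation}
is required to be bijective.

A \emph{line bundle} $\calL$ on the triple consists of line bundles $L$ on $Y$ and $N$ on $Z$, called its fibres, and for each $y\in Y(R)$ an invertible $R$-module $\calL_y$ with isomorphisms
\[
\calL_y[\tfrac 1p]\simeq y^*L,\qquad \calL_y\otimes_R\ov R\simeq \spe(y)^*N,
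\]
all compatible with base change along maps of test rings.
\end{definition}

A sheaf $F$ has \emph{representable fibres} $Y$ and $Z$ if its restriction to test rings is the functor of a rigid space $Y$, and its restriction to perfect $k$-algebras is that of a perfect variety $Z$. A line bundle on $F$ assigns an invertible $R$-module $\calL_y$ to each $y\in F(R)$, compatibly with base change. We say that its generic fibre is a line bundle $L$ on $Y$ if $\calL_y[\frac 1p]\simeq y^*L$ functorially on test rings.

\begin{proposition}\label{prop:triples}
Let $F$ and $G$ be sheaves.
\begin{enumerate}
\item[{\rm (i)}] A map $F\to G$ is the same thing as a natural transformation on test rings together with one on perfect $k$-algebras, compatible with $R\to\ov R$ for all test rings $R$.
\item[{\rm (ii)}] If $F$ has representable fibres $Y$ and $Z$, then the maps $F(R)\to F(\ov R)$ define a triple.
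\end{enumerate}
\end{proposition}

\begin{proof}
Any $A\in\Perfd$ has a cover $A\to R\times\ov A$, where $R$ is a product of rings $\calO_C$, one for each continuous rank $1$ valuation on $A[\frac 1p]$. So maps $F\to G$ correspond to natural transformations on the full subcategory of rings $R\times P$, with $R$ a test ring and $P$ perfect. Direct factors of test rings are test rings, and these are $p$-torsion free. Thus, after splitting its target by idempotents, any map in this subcategory is a projection followed by a map of test rings, a map of perfect rings, or a composite $R\to\ov R\to P'$. This proves (i).

For (ii), let $C^+\to V$ be a map to a $p$-complete valuation ring of rank $\leq 1$. It factors through $\kappa^+$ if $p=0$ in $V$, and through the localization $\calO_C$ otherwise. So $C^+\to \calO_C\times\kappa^+$ is a cover. As $\calO_C\otimes_{C^+}\kappa^+=\kappa$, the sheaf axiom for this cover is the bijectivity of \eqref{eq:excision}.
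\end{proof}

\section{Descent to formal models}\label{sec:descent}

The data in a triple are indexed by very large rings. In this section, we show that they are nevertheless defined on a formal scheme of finite type.

Fix a rigid space $Y$ over $S_\eta$. A \emph{model} of $Y$ is a flat formal $S$-scheme $\fY$ with generic fibre $Y$. We use Raynaud's theory freely, \cite{BL}: models exist; any two have a common admissible blow-up; an admissible blow-up of an open subset extends to the whole model; and every quasicompact open of $Y$, and every line bundle on $Y$, comes from some model. For $y\in Y(R)=\fY(R)$, write $\ov y\in\ov\fY(\ov R)$ for the reduction.

Let $\langle Y\rangle=\lim_\fY|\fY|$. This is a spectral space which surjects onto each $|\fY|$. For $x\in\langle Y\rangle$, set
\[
D_x=\varinjlim_\fY\calO_{\fY,x},\qquad V_x=D_x\Big/\bigcap_np^nD_x .
\]
The following lemma is standard, cf.\ \cite{FK}.

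\begin{lemma}\label{lem:valuation}
The ring $V_x$ is a valuation ring in which $p\neq 0$, and every nonzero element of $V_x$ divides a power of $p$.
\end{lemma}

\begin{proof}
The ring $D_x$ is local and $p$-torsion free, so $V_x$ is $p$-torsion free. A finitely generated ideal of $D_x$ containing a power of $p$ becomes invertible on a blow-up, so it is generated by one of its given generators. If $d\notin p^nD_x$, then applying this to $(d,p^n)$ shows that $d$ divides $p^n$. Applying it to two such elements shows that one divides the other.
\end{proof}

\begin{construction}
Extend $V_x$ to a valuation ring of an algebraic closure of $V_x[\frac 1p]$, and let $C_x^+$ be its $p$-adic completion. This is a test ring, faithfully flat over $V_x$. Its value group is the divisible hull of that of $V_x$, and its residue field is algebraic over that of $V_x$. There is a tautological point $y_x\in Y(C_x^+)$. Let $R_Y=\prod_{x\in\langle Y\rangle}C_x^+$ and $y_Y=(y_x)_x\in Y(R_Y)$.
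\end{construction}

\begin{lemma}\label{lem:cover}
For any model $\fY$, the map $\ov y_Y:\Spec(\ov{R_Y})\to\ov\fY$ is a $v$-cover.
\end{lemma}

\begin{proof}
Let $V$ be a valuation ring with a map $\Spec(V)\to\ov\fY$. After extending $V$, its generic point lifts compatibly to all admissible blow-ups of $\fY$. By properness, so does $\Spec(V)$. The closed point then determines some $x\in\langle Y\rangle$ and a map $D_x\to V$. This map kills $p$, so it factors through $V_x$. By faithful flatness, it extends to $C_x^+$ after a further extension of $V$.
\end{proof}

A \emph{marked point} $(R,y,a)$ consists of a test ring $R$, a point $y\in Y(R)$, and a map $a:R\to\Omega$ to an algebraically closed field of characteristic $p$. It induces an $\Omega$-point of every model, and thus lies over some $x\in\langle Y\rangle$. Call two marked points with the same $\Omega$ \emph{equivalent} if they induce the same $\Omega$-point of every model. Any marked point over $x$ is equivalent to one of the form $(C_x^+,y_x,b)$, where $b$ is an embedding of the residue field of $C_x^+$. The next lemma lets us compare functorial data at equivalent points.

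\begin{lemma}\label{lem:amalgam}
Let $(R,y,a)$ and $(R',y',a')$ be equivalent. After enlarging $\Omega$, there is a marked point $(C^+,y'',c)$, with $C^+$ a valuation ring and $\ker(c)$ its maximal ideal, and there are maps $\alpha:R\to C^+$ and $\alpha':R'\to C^+$ such that
\[
\alpha(y)=y''=\alpha'(y'),\qquad c\alpha=a,\qquad c\alpha'=a'.
\]
\end{lemma}

\begin{proof}
Let $x$ be the common image in $\langle Y\rangle$. Let $B$ and $B'$ be the $p$-adic completions of the local rings of $R$ at $\ker(a)$ and of $R'$ at $\ker(a')$. The points $y$ and $y'$ give maps from $D_x$ to $B$ and $B'$, and these factor through $V_x$. Both rings are $p$-torsion free, and hence flat over $V_x$ by Lemma \ref{lem:valuation}. So $E=B\otimes_{V_x}B'$ is $p$-torsion free.

As the marked points are equivalent, $a$ and $a'$ define a map $E\to\Omega$. Its kernel $\mathfrak q$ contains a minimal prime $\mathfrak q_0$, and $p\notin\mathfrak q_0$ since $p$ is a nonzerodivisor. Choose a valuation ring with algebraically closed fraction field dominating $(E/\mathfrak q_0)_{\mathfrak q}$, and let $C^+$ be its $p$-adic completion. Both $\alpha(y)$ and $\alpha'(y')$ are the point given by $D_x\to E\to C^+$. To get $c$, embed $\Omega$ and the residue field of $C^+$ in a common extension of the residue field of $\mathfrak q$.
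\end{proof}

Now we can prove the descent result.

\begin{proposition}\label{prop:descent}
Let $\fY$ be a model, and let $T$ be a perfect variety over $\ov\fY$. Assume that for each test ring $R$ and $y\in Y(R)$ we are given a lift $\sigma(y)\in T(\ov R)$ of $\ov y$, functorially in $R$. Then there is an admissible blow-up $\fY'\to\fY$ and a $\ov\fY$-morphism $\tau:\ov{\fY'}\to T$ with $\sigma(y)=\tau\circ\ov y$ for all $y$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:amalgam} and functoriality, the point $a(\sigma(y))\in T(\Omega)$ depends only on the equivalence class of $(R,y,a)$.

Let $P=\Spec(\ov{R_Y})$, and let $B\subset P\times_kP$ be the locus where the two pullbacks of $\sigma(y_Y)$ differ. This is the preimage of the complement of the diagonal in $T\times_kT$, so it is a quasicompact open. As $\fY'$ varies, the $P\times_{\ov{\fY'}}P$ form a cofiltered family of closed subsets of $P\times_kP$. A geometric point of their intersection is a pair of equivalent marked points, so the intersection misses $B$. By quasicompactness, a single $P\times_{\ov{\fY'}}P$ misses $B$. This scheme is reduced, so the two pullbacks agree on it. By Lemma \ref{lem:cover} and Theorem \ref{thm:cited} (iii), $\sigma(y_Y)$ descends to a $\ov\fY$-morphism $\tau:\ov{\fY'}\to T$.

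For general $y$, the identity $\sigma(y)=\tau\circ\ov y$ can be checked at geometric points of $\Spec(\ov R)$. It holds there because every marked point is equivalent to one of the form $(R_Y,y_Y,b)$.
\end{proof}

\begin{corollary}\label{cor:special}
Let $(Y,Z,\spe)$ be a triple. There is a model $\fY$ and a proper $\ov S$-morphism $f:\ov\fY\to Z$ such that $\spe(y)=f\circ\ov y$ for all $y$.
\end{corollary}

\begin{proof}
Starting from any model $\fY_0$, we get $f$ by applying Proposition \ref{prop:descent} to $T=\ov{\fY_0}\times_{\ov S}Z$. It is separated, and we check that it is universally closed. Let $V$ be a valuation ring with fraction field $\kappa_0$, let $u\in\ov\fY(\kappa_0)$, and let $z\in Z(V)$ extend $f(u)$. We must extend $u$ to a $V$-point over $z$, and may enlarge $V$ to do so.

The local ring of $\fY$ at $u$ is noetherian and $p$-torsion free, so it has a local map to a discrete valuation ring of characteristic $0$. Enlarging the latter, we find a field $C$ with residue field $\kappa\supset\kappa_0$, and $y\in Y(\calO_C)$ with $\ov y=u$. Extend $V$ to a valuation ring $\kappa^+$ of $\kappa$, and let $C^+\subset\calO_C$ be its preimage. By \eqref{eq:excision}, the pair $(y,z)$ comes from a point of $Y(C^+)$. Its reduction is the required extension.
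\end{proof}

For $U\subset Z$ open, let $\fY_U\subset\fY$ be the open formal subscheme $f^{-1}(U)$, and let $Y_U$ be its generic fibre. Then $Y_U(R)=\spe^{-1}(U(\ov R))$. So $Y_U$ is the tube mentioned in the introduction, and $(Y_U,U,\spe)$ is again a triple.

Next, we treat line bundles. If $\calM$ is an extension of $L^m$ to a model, then $y^*\calM$ and $\calL_y^m$ are both invertible $R$-submodules of $y^*L^m$, and we can ask whether they are equal.

\begin{proposition}\label{prop:linebundle}
Let $\calL$ be a line bundle on a triple, with fibres $L$ and $N$. Then one can choose $(\fY,f)$ as in Corollary \ref{cor:special}, an integer $m\geq 1$, and an extension $\calM$ of $L^m$ to a line bundle on $\fY$, such that $y^*\calM=\calL_y^m$ for all $y$, and $\calM|_{\ov\fY}\simeq f^*N^m$.
\end{proposition}

\begin{proof}
Let $\calM$ be an extension of some $L^m$ to some model. Say that $\calM$ is \emph{correct} at $(R,y,a)$ if $y^*\calM$ and $\calL_y^m$ agree over the local ring of $R$ at $\ker(a)$. This is a valuation ring, so one of the two lattices contains the other, and their equality can be tested along any local map to a ring $C^+$. By Lemma \ref{lem:amalgam}, correctness thus depends only on the underlying point $x\in\langle Y\rangle$, and means that $y_x^*\calM=\calL_{y_x}^m$.

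We claim that the set of $x$ at which $\calM$ is correct is open. Its complement is the image of a closed subset of $\Spec(\ov{R_Y})$ under a spectral map, so it is closed in the constructible topology. By \cite[Tag 0903]{Stacks}, it remains to see that correctness passes to generalizations. But the generalizations of $x$ are the points of $\Spec(V_x/p)$, and these all lift to $\Spec(C_x^+/p)$.

Now fix $x$, and let $\calM_0$ be any extension of $L$. Then $\calL_{y_x}=u\cdot y_x^*\calM_0$ for some $u\in C_x^+[\frac 1p]^\times$. Some power $u^m$ has the same valuation as $d/p^n$, where $d\in D_x$ divides a power of $p$. Near $x$, the ideal $(d)$ is an open ideal on some model. Extend it to a coherent open ideal on the whole model, and blow it up to get an invertible ideal $\calJ$. Then $p^{-n}\calJ\calM_0^m$ is correct at $x$.

By quasicompactness, and after passing to powers, we find a model $\fY$, a finite open cover $\fY=\bigcup\fY_j$, and extensions $\calM_j$ of a single $L^m$ such that $\calM_j$ is correct at all points over $\fY_j$. Each ratio $\calM_i\calM_j^{-1}$ is an invertible fractional ideal. After blowing up the ideals $p^n(\calM_i\calM_j^{-1}+\calO_\fY)$ for large $n$, we may assume that at each point of $\fY$, one of $\calM_i$ and $\calM_j$ contains the other. Their equality can then be tested on the rings $C_x^+$, so $\calM_i=\calM_j$ on $\fY_i\cap\fY_j$. Gluing gives a line bundle $\calM$ that is correct everywhere. As all maximal ideals of a test ring contain $p$, this means that $y^*\calM=\calL_y^m$ for all $y$.

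We may assume that $f$ is defined on $\ov\fY$. Reduction now gives isomorphisms $\ov y^*\calM\simeq\ov y^*f^*N^m$, functorial in $y$. Apply Proposition \ref{prop:descent} to $T=\Isom(\calM|_{\ov\fY},f^*N^m)$.
\end{proof}

\section{Contractions}\label{sec:contraction}

In this section, we contract the model of Corollary \ref{cor:special} along $f$, and deduce the representability criterion.

\subsection{Lifting sections}
By an \emph{ample ideal} on a flat formal scheme $\fY$, we mean an invertible ideal of definition $\calI$ which, as a line bundle, is ample on the special fibre. If $\fY$ has one, so does any admissible blow-up: take $\calI^n\calJ$, where $\calJ$ is the exceptional ideal and $n\gg 0$. The same argument shows that a formally ample line bundle has a power with an ample extension on every sufficiently fine model. In particular, formal ampleness passes to quasicompact opens.

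We will use the following fact. Let $T$ be a noetherian scheme on which $p$ is nilpotent, let $\calM$ be a line bundle on $T$, and let $t$ be a section of $\calM$ over $(T_\red)_\perf$. Then $t^q$ lifts to $T$ for $q\gg 0$. Indeed, a power of $t$ is defined on $T_\red$, and two local lifts of it have the same $p^r$-th power modulo the $(r+1)$-st power of the nilradical.

\begin{lemma}\label{lem:affine}
Let $\fY$ be a flat formal scheme with an ample ideal $\calI$, and let $f:\ov\fY\to U$ be a proper map to an affine perfect variety. Let $B=H^0(\fY,\calO_\fY)$.
\begin{enumerate}
\item[{\rm (i)}] Let $\calM$ be a line bundle on $\fY$ that is trivial on $\ov\fY$, and let $t\in H^0(\ov\fY,\calM)$. Then $t^q$ lifts to $H^0(\fY,\calM^q)$ for $q\gg 0$.
\item[{\rm (ii)}] The ring $B$ is topologically of finite type over $\calO$. The map $\pi:\fY\to\Spf(B)$ is proper, satisfies $\pi_*\calO_\fY=\calO_{\Spf(B)}$, and is an isomorphism on generic fibres.
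\item[{\rm (iii)}] One has $\ov B=H^0(\ov\fY,\calO_{\ov\fY})$, and this ring is integral over $H^0(U,\calO_U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_j\subset\fY$ be the scheme defined by $\calI^j$. Choose functions $z_1,\ldots,z_r$ defining a closed immersion $U\hookrightarrow(\A^r_k)_\perf$. For large $q$, the $f^*z_i^q$ lift to $T_1$. The resulting map $T_1\to\A^r_\calO$ is proper, as this can be checked on perfect special fibres. By Serre vanishing, there is some $j_0\geq 1$ with
\[
H^1(T_1,\calI^j/\calI^{j+1})=0\qquad\text{for all }j\geq j_0 .
\]
For (i), take $q$ so large that both $t^q$ and the $q$-th power of a generator of $\calM|_{\ov\fY}$ lift to $T_{j_0}$. Then $\calM^q|_{T_1}$ is trivial. So the obstruction to lifting a section of $\calM^q$ from $T_j$ to $T_{j+1}$ lies in $H^1(T_1,\calI^j/\calI^{j+1})$, which does not depend on $q$ and vanishes for $j\geq j_0$. This proves (i).

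In particular, the $f^*z_i^q$ lift to elements $x_i\in B$. These define a proper map $\fY\to\Spf(\calO\langle x_1,\ldots,x_r\rangle)$. By the finiteness theorem, \cite[3.4.2]{EGA}, $B$ is finite over $\calO\langle x_1,\ldots,x_r\rangle$, and $\pi$ is the Stein factorization. By \cite[5.4.5]{EGA}, $\fY$ is the completion of a projective $B$-scheme $\mathcal Y$ on which $\calI$ is ample, and $H^0(\mathcal Y,\calO_{\mathcal Y})=B$. As $\calI$ contains a power of $p$, it is trivial on $\mathcal Y[\frac 1p]$. So this scheme is proper and quasi-affine over $B[\frac 1p]$, hence finite, hence equal to $\Spec(B[\frac 1p])$. This proves (ii).

If $b\in B$ vanishes on $\ov\fY$, then a power of $b$ is locally divisible by $p$, and thus lies in $pB$ by flatness. So $\ov B\to H^0(\ov\fY,\calO_{\ov\fY})$ is injective. It is surjective by (i), and integrality follows from the finiteness of $B$ over $\calO\langle x_1,\ldots,x_r\rangle$.
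\end{proof}

Note that $f$ need not be surjective, and need not have connected fibres. To obtain exactly the prescribed special fibre, we follow the Stein factorization by a pushout.

\begin{proposition}\label{prop:contraction}
Let $\fY$ be a flat formal $S$-scheme, and let $f:\ov\fY\to Z$ be a proper map of perfect varieties over $\ov S$. Assume that $Z$ is covered by opens $U$ such that $\fY_U$ has an ample ideal. Then there is a map $\pi:\fY\to X$ of formal $S$-schemes that is an isomorphism on generic fibres, and an identification $\ov X=Z$ under which $\ov\pi=f$.

Moreover, if $\calM$ is a line bundle on $\fY$ with $\calM|_{\ov\fY}\simeq f^*N$, then for $q\gg 0$ there is a line bundle on $X$ that pulls back to $\calM^q$ on $\fY$ and to $N^q$ on $Z$.
\end{proposition}

\begin{proof}
Call an affine open $U\subset Z$ \emph{small} if it lies over an affine open of $S$ and $\fY_U$ has an ample ideal. Affine opens of small opens are small. Let $B_U=H^0(\fY_U,\calO_\fY)$. By Lemma \ref{lem:affine}, $\Spec(\ov{B_U})$ maps to $U$, and for small $U'\subset U$, the open of $\Spf(B_U)$ lying over $U'$ is $\Spf(B_{U'})$. So the $\Spf(B_U)$ glue to a model $X_1$ of $\fY_\eta$, and $f$ factors through an integral map $g:\ov{X_1}\to Z$.

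Write $Z$ as the perfection of a reduced $k$-scheme $Z_1$ of finite type. Let $\calO_{Z_0}\subset\calO_Z$ be the $\calO_S$-subalgebra generated by the $q$-th powers of sections of $\calO_{Z_1}$. Then $Z_0$ is an $S_k$-scheme of finite type with perfection $Z$. For $q\gg 0$, the map $g$ comes from a finite $S_k$-morphism $(X_{1,k})_\red\to Z_0$.

For small $U$, let $A_U=H^0(U,\calO_{Z_0})$, and set
\[
\Gamma_U=B_U\times_{B_U/\sqrt{pB_U}}A_U .
\]
Its quotient by $p^nB_U\times 0$ is the ring of functions over $U$ on the pushout of the thickening $(X_{1,k})_\red\subset X_1\otimes\calO/p^n$ along the affine map to $Z_0$. This pushout is a scheme, and is a thickening of $Z_0$, by \cite[Tag 07RT]{Stacks}. Since
\[
p^n\Gamma_U\subset p^nB_U\times 0\subset p^{n-1}\Gamma_U,
\]
the pushouts form a $p$-adic formal scheme $X$ over $S$, covered by the $\Spf(\Gamma_U)$.

The projection $\Gamma_U\to A_U$ is surjective, with topologically nilpotent kernel, so $\ov X=Z$. In particular, $X$ is separated. Lift generators of the $k$-algebra $A_U$ to get a map $\calO\langle x_1,\ldots,x_r\rangle\to\Gamma_U$. Then $B_U/\sqrt{pB_U}$ is a finite module over the source, and hence so is $B_U$. Thus the submodule $\Gamma_U\subset B_U\times A_U$ is finite as well, and $X$ is of finite type. Finally, $\Gamma_U[\frac 1p]=B_U[\frac 1p]$, so $\fY\to X_1\to X$ is an isomorphism on generic fibres.

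For the last assertion, cover $Z$ by finitely many small $U_i$ on which $N$ has a generator $t_i$. By Lemma \ref{lem:affine} (i), $f^*t_i^q$ lifts to a generator $s_i$ of $\calM^q$ on $\fY_{U_i}$. For $q\gg 0$, all $(t_i/t_j)^q$ are sections of $\calO_{Z_0}$. The pairs $(s_i/s_j,(t_i/t_j)^q)$ then form a cocycle with values in $\calO_X^\times$, which defines the desired line bundle.
\end{proof}

\subsection{The criterion}
We prove the criterion for triples, as this form is convenient in applications.

\begin{theorem}\label{thm:triple}
Let $(Y,Z,\spe)$ be a triple over $S$. The following are equivalent.
\begin{enumerate}
\item[{\rm (i)}] It is the triple of a formal $S$-scheme $X$.
\item[{\rm (ii)}] $Z$ is covered by opens $U$ such that $Y_U$ is affinoid.
\item[{\rm (iii)}] $Z$ is covered by opens $U$ such that $(Y_U,U,\spe)$ carries a line bundle with formally ample generic fibre.
\end{enumerate}
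Assume that these conditions hold, that $Z$ is proper over $\ov S$, and that some line bundle on the triple is relatively ample on $Z$. Then $X$ can be chosen to be projective over $S$.
\end{theorem}

\begin{proof}
An affine cover of $X$ shows that (i) implies (ii). The trivial bundle on an affinoid is formally ample, so (ii) implies (iii).

Assume (iii), and choose $(\fY,f)$ by Corollary \ref{cor:special}. We may assume that there are finitely many opens $U$, and that on each of them the special fibre $N$ of the given line bundle is trivial. Fix one $U$, and let $L$ be the generic fibre. By Proposition \ref{prop:linebundle}, after an admissible blow-up of $\fY_U$, some $L^m$ has an extension $\calM$ that is trivial on the perfect special fibre. After a further blow-up, and replacing $m$ by a multiple, $L^m$ also has an ample extension $\calH$. Multiplying $\calH$ by a power of $p$, we arrange that $\calH\subset p\calM$. Then
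\[
\calI=\calH\otimes\calM^{-1}
\]
is an invertible ideal that is contained in $(p)$ and contains a power of $p$. On the perfect special fibre, it is isomorphic to $\calH$. So it is an ample ideal, by \cite[Lemma 3.6]{BS17}.

Extend these finitely many blow-ups to $\fY$, and pass to a model dominating all of them. Proposition \ref{prop:contraction} now gives $\pi:\fY\to X$ with $X_\eta=Y$ and $\ov X=Z$. For $y\in Y(R)$, the corresponding point of $X(R)$ is $\pi\circ y$, whose reduction is $f\circ\ov y=\spe(y)$. This proves (i).

For the last assertion, choose $\fY$ so that Proposition \ref{prop:linebundle} also applies to the given line bundle. By Proposition \ref{prop:contraction}, a power of its special fibre extends to $X$. Properness and ampleness can be checked on $\ov X=Z$, by \cite[Lemmas 3.4, 3.6]{BS17}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:proj}]
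By Proposition \ref{prop:triples}, $F$ defines a triple, and $F\simeq X$ as soon as the two triples are isomorphic. So Theorem \ref{thm:main} follows from Theorem \ref{thm:triple}. In Theorem \ref{thm:proj}, the conditions are clearly necessary. Conversely, an ample line bundle on a proper rigid space is formally ample, as one sees by taking the closure of a projective embedding. Thus Theorem \ref{thm:triple} gives a projective formal scheme, which is algebraic by \cite[5.4.5]{EGA}.
\end{proof}

In one case, the positivity hypothesis is automatic. It should be compared with \cite{Tak}.

\begin{corollary}\label{cor:finite}
Any triple over $S$ with $Y$ finite over $S_\eta$ is the triple of a formal $S$-scheme.
\end{corollary}

\begin{proof}
The preimages in $Z$ of affine opens of $S$ have affinoid tubes.
\end{proof}

\section{Isogenies of Breuil--Kisin--Fargues modules}\label{sec:isog}

In this section, we prove Theorem \ref{thm:isog}. We first record what is needed, here and in \S\ref{sec:closure}, about the Witt vector affine Grassmannian.

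\begin{theorem}[{\cite[Theorems 1.1, 5.7, 8.3]{BS17}}]\label{thm:BS}
Let $P$ be a perfect ring. To an inclusion $M'\subset M$ of finite projective $W(P)$-modules with cokernel killed by a power of $p$, one can attach an invertible $P$-module $\widetilde{\det}(M/M')$, functorially in isomorphisms and in $P$. A filtration of $M/M'$ whose gradeds $Q_i$ are finite projective $P$-modules identifies it with $\bigotimes_i\det Q_i$. The functor of finite projective $W(P)$-modules $p^aW(P)^n\subset M'\subset W(P)^n$ is a proper perfect variety, on which $\widetilde{\det}(W(P)^n/M')$ is ample.
\end{theorem}

\begin{definition}
A \emph{Breuil--Kisin--Fargues module of height $\leq h$} over $R\in\Perfd$ is a finite projective $\Ainf(R)$-module $M$ with maps $\Phi:\varphi^*M\to M$ and $\Psi:M\to\varphi^*M$ whose composites are both $\xi^h$. Such a module on a formal scheme $S$ is a rule assigning one over $R$ to each $s\in S(R)$, compatibly with base change.

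Given $M$ on $S$, let $\Isog_a(M)(R)$ be the set of pairs $(s,M')$, where $s\in S(R)$, and $M'$ is a finite projective $\Ainf(R)$-module with
\[
p^aM_s\subset M'\subset M_s,\qquad \Phi(\varphi^*M')\subset M',\qquad \Psi(M')\subset\varphi^*M'.
\]
\end{definition}

The map $\Psi$ is determined by $\Phi$ up to the choice of $\xi$, which does not affect these conditions. By Theorem \ref{thm:cited} (ii), $\Isog_a(M)$ is a sheaf.

The point of departure is that $M'$ is a Witt vector lattice over the perfect ring $R^\flat$. Fix $s$, and assume that $M_s$ is free. As $p^aM_s\subset M'$, the map $p^a\Phi$ always carries $\varphi^*M'$ into $M'$. The condition on $\Phi$ says that the resulting map of finite projective modules is divisible by $p^a$, which amounts to the vanishing of finitely many Witt coordinates. The same holds for $\Psi$. Thus, by Theorem \ref{thm:BS}:
\begin{equation}\label{eq:closed}
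\text{the $M'$ lying over $s$ are the $R^\flat$-points of a closed subscheme of a Witt vector Grassmannian over $R^\flat$.}
\end{equation}
This is parallel to Kisin's construction of moduli of finite flat models, \cite{Kis}.

\begin{lemma}\label{lem:isogfibres}
The sheaf $\Isog_a(M)$ has representable fibres $Y$ and $Z$. Here $Y$ is finite \'etale over $S_\eta$, and $Z$ is proper over $\ov S$, with relatively ample line bundle $N=\widetilde{\det}(M/M')$.
\end{lemma}

\begin{proof}
On perfect rings, $M$ is a vector bundle on $W(\ov S)$, so it is free Zariski locally on $\ov S$. The assertion about $Z$ thus follows from \eqref{eq:closed} and Theorem \ref{thm:BS}.

Let $\Spa(B,B^+)\to S_\eta$ be a map from an affinoid perfectoid space. The element $\xi$ is a unit of $W(B^\flat)$, so $M\otimes W_a(B^\flat)$ is an \'etale $\varphi$-module. It corresponds to a $\Z/p^a$-local system on $\Spec(B^\flat)$, \cite[Proposition 4.1.1]{Katz}, and thus, by tilting, to one on $\Spa(B,B^+)$. Finite \'etale covers satisfy $v$-descent, \cite[Proposition 9.7, Lemma 15.6]{Sch17}, so these come from a local system $T$ on $S_\eta$. Let $Y\to S_\eta$ be the finite \'etale space of subgroups of $T$.

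If $R=\prod_iC_i^+$ is a test ring and $(s,M')\in\Isog_a(M)(R)$, then the local system attached to $M'$ maps to $s^*T$. Taking the image defines a map $\Isog_a(M)(R)\to Y(R)$, functorial in $R$. By \eqref{eq:closed} and Lemma \ref{lem:test}, both sides are the products of their values on the $C_i^+$. So it is enough to check bijectivity for $R=C^+$ and fixed $s$. By \eqref{eq:closed} and the valuative criterion, the $M'$ correspond to lattices over $W(C^\flat)$, lying between $p^aM$ and $M$, on which $\Phi$ is an isomorphism. As $C^\flat$ is algebraically closed, these correspond to subgroups of $T_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isog}]
By Lemma \ref{lem:isogfibres}, Proposition \ref{prop:triples} and Corollary \ref{cor:finite}, $\Isog_a(M)$ is a formal $S$-scheme. For projectivity, by Theorem \ref{thm:triple}, it is enough to find a line bundle on the triple with special fibre $N^{p-1}$. We obtain it by untilting the determinant.

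Let $y=(s,M')$ be a point over a test ring $R$. The invertible $R^\flat$-module
\[
\calL_y^\flat=\widetilde{\det}(M_s/M')^{p-1}
\]
is free, as $R^\flat$ is a product of local rings. Push out its torsor of generators along $\sharp:R^{\flat\times}\to R^\times$ to get an invertible $R$-module $\calL_y$. The reduction of $\sharp$ is the natural map $R^\flat\to\ov R$, so $\calL_y\otimes_R\ov R=\spe(y)^*N^{p-1}$.

Let $B=R[\frac 1p]$. Over $W(B^\flat)$, the map $\Phi$ identifies the pair $M'\subset M_s$ with its Frobenius pullback. Thus it identifies the determinant with its $p$-th power, which gives a generator of $\calL_y^\flat\otimes B^\flat$. Applying $\sharp:B^{\flat\times}\to B^\times$ turns this into a generator of $\calL_y[\frac 1p]$. All of this is functorial in $R$, so we have a line bundle with fibres $\calO_Y$ and $N^{p-1}$.
\end{proof}

\section{Subvarieties of the integral affine Grassmannian}\label{sec:closure}

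In this section, we prove Theorem \ref{thm:closure}. Until the last step, we work with $\GL_n$.

\subsection{The generic fibre}
Recall that $\Gr_{\GL_n}$ sends a perfectoid Huber pair $(B,B^+)$ over $\calO$ to the set of $\BdR(B)$-lattices $\Xi\subset \BdR(B)[\frac 1\xi]^n$. Here $\BdR(B)=W(B)$ if $p=0$ in $B$. Multiplication by the ideal $(\xi)$ is an automorphism, so it is enough to consider Schubert cells $\Gr_\mu$ with $\mu=(\mu_1\geq\ldots\geq\mu_n\geq 0)$. Such a cell parametrizes, in characteristic $0$, those $\Xi\subset\Xi_0=\BdR(B)^n$ with cokernel $\bigoplus_j\BdR/\xi^{\mu_j}$ at all geometric points.

Let $h=\mu_1$ and $\Xi_i=\Xi+\xi^i\Xi_0$. Write $\{i\}$ for the twist by the $i$-th power of $(\xi)/(\xi^2)$. The $B$-module $E_i=(\Xi_i/\Xi_{i+1})\{-i\}$ is finite projective of rank $\#\{j\mid\mu_j>i\}$, and the chain of quotients
\[
B^n\twoheadrightarrow E_0\twoheadrightarrow\ldots\twoheadrightarrow E_{h-1}
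\]
defines the Bia\l ynicki-Birula map $\Gr_\mu\to\Fl_\mu^\diamondsuit$ to a flag variety, \cite[Proposition 3.4.3]{CS}, \cite[Proposition 19.4.2]{SW}. The line bundle $\bigotimes_i\det E_i$ is ample on $\Fl_\mu$. We use the following result of Howe--Klevdal, which builds on \cite[\S 7]{Sch13}.

\begin{theorem}[{\cite[\S 5]{HK}}]\label{thm:HK}
Let $Y$ be a seminormal rigid space. The Bia\l ynicki-Birula map identifies maps $Y^\diamondsuit\to\Gr_\mu$ with those morphisms $Y\to\Fl_\mu$ that satisfy Griffiths transversality on the smooth locus, for the trivial connection.
\end{theorem}

\begin{example}\label{ex:Gauss}
Let $Y\subset\P^{n-1}_K$ be smooth and closed, of pure dimension $d$. Send a point to the flag in $K^n$ consisting of the corresponding line and the cone over the embedded tangent space. This map satisfies Griffiths transversality. So $Y$ embeds in $\Gr_\mu$, where $\mu=(2,\ldots,2,1,\ldots,1,0)$ has $d$ entries equal to $1$.
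\end{example}

Now let $\iota:Y^\diamondsuit\to\Gr_\mu$ be as in Theorem \ref{thm:closure}. Theorem \ref{thm:HK} gives a morphism $Y\to\Fl_\mu$. Applied to finite extensions of $K$, the same theorem shows that this morphism is injective on classical points. As $Y$ is proper, the morphism is finite. So $Y$ is projective, and the pullback $L$ of $\bigotimes_i\det E_i$ is ample.

\subsection{Specialization}
To specialize a lattice, we extend it over $\Ainf$ one step of the filtration $\Xi_i$ at a time.

\begin{lemma}\label{lem:extend}
Let $R$ be a test ring, and let $\Xi\in\Gr_\mu(R[\frac 1p],R)$. There is a unique chain
\[
\Ainf(R)^n=\Lambda_0\supset\Lambda_1\supset\ldots\supset\Lambda_h
\]
of finite projective $\Ainf(R)$-modules such that each $Q_i=\Lambda_i/\Lambda_{i+1}$ is a finite projective $R$-module, and $\Lambda_i\otimes\BdR(R[\frac 1p])=\Xi_i$. It is compatible with maps of test rings.
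\end{lemma}

\begin{proof}
Assume that $\Lambda_i$ has been constructed, so $(\Lambda_i/\xi)[\frac 1p]=\Xi_i/\xi\Xi_i$. The module $Q_i$ has to be $p$-torsion free, with $Q_i[\frac 1p]=\Xi_i/\Xi_{i+1}$. So the only possibility is to let $Q_i$ be the image of $\Lambda_i$ in $\Xi_i/\Xi_{i+1}$, and $\Lambda_{i+1}$ the kernel. This image is finitely generated and embeds in a finite free $R$-module. As finitely generated ideals of $R$ are projective by Lemma \ref{lem:test}, it is projective. Thus $Q_i$ has a resolution of length $1$ by finite projective $\Ainf(R)$-modules, and $\Lambda_{i+1}$ is finite projective.

The sequence $0\to\Lambda_{i+1}\to\Lambda_i\to Q_i\to 0$ stays exact over any $\Ainf(R)$-algebra in which $\xi$ is a nonzerodivisor. Applied to $\BdR(R[\frac 1p])$, this shows that $\Lambda_{i+1}$ extends $\Xi_{i+1}$. Applied to $\Ainf(R')$ and combined with uniqueness, it gives the compatibility with $R\to R'$.
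\end{proof}

Let $Z$ be the proper perfect variety of lattices between $p^hW(P)^n$ and $W(P)^n$, and let $N$ be its ample line bundle from Theorem \ref{thm:BS}. For $y\in Y(R)$, apply Lemma \ref{lem:extend} to $\iota(y)$, and set
\[
\spe(y)=\Lambda_h\otimes_{\Ainf(R)}W(\ov R)\in Z(\ov R),\qquad \calL_y=\bigotimes_{i=0}^{h-1}\det\nolimits_R\big(Q_i\{-i\}\big).
\]

\begin{lemma}\label{lem:polarized}
These data form a triple $(Y,Z,\spe)$, and a line bundle on it with fibres $L$ and $N$.
\end{lemma}

\begin{proof}
As $Y$ is proper, $Y(C^+)=Y(\calO_C)$. As $Z$ is separated, $Z(\kappa^+)\to Z(\kappa)$ is injective. So \eqref{eq:excision} is bijective. By construction, $Q_i\{-i\}[\frac 1p]=E_i$, so $\calL_y[\frac 1p]=y^*L$. Over $\ov R$, the twist $(\xi)/(\xi^2)$ has the canonical generator $p$, and the $Q_i\otimes\ov R$ are the gradeds of a filtration of $W(\ov R)^n/\spe(y)$. Thus $\calL_y\otimes\ov R=\spe(y)^*N$ by Theorem \ref{thm:BS}.
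\end{proof}

\subsection{Proof of Theorem \ref{thm:closure}}
By Lemma \ref{lem:polarized}, Theorem \ref{thm:triple} and \cite[5.4.5]{EGA}, the triple comes from a projective $\calO$-scheme $X'$. Let $G(R)$ be the set of finite projective $\Ainf(R)$-modules between $\xi^h\Ainf(R)^n$ and $\Ainf(R)^n$. This is a sheaf by Theorem \ref{thm:cited} (ii), and its special fibre is $Z$. By Proposition \ref{prop:triples} (i), the rule $y\mapsto\Lambda_h$ and the identity of $Z$ define a map $X'\to G$. Let $X\subset X'$ be the scheme-theoretic closure of the generic fibre; it is flat and projective.

Locally, a $(B,B^+)$-point of $X^\diamondsuit$ is a point of $X(B^+)$. Extending scalars from $\Ainf(B^+)$ to $\BdR(B)$ thus gives a map $X^\diamondsuit\to\Gr_{\GL_n}$. On the generic fibre, it agrees with $\iota$ at all geometric points, so it extends $\iota$, as $\Gr_{\GL_n}$ is separated. It is injective on $(C,C^+)$-points: in characteristic $0$ this is our hypothesis, and in characteristic $p$ the map is the inclusion
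\[
X(C^+)\subset Z(C^+)\subset Z(C).
\]
It is also proper, since $X^\diamondsuit$ is proper over $\Spd(\calO)$. A proper map of $v$-sheaves that is injective on geometric points is a closed immersion, cf.\ \cite[\S 17.4]{SW}, \cite[\S 2]{AGLR}. This proves the theorem for $\GL_n$.

For a general parahoric $\calG$, there is a representation $\calG\hookrightarrow\GL_n$ for which $\Gr_\calG\to\Gr_{\GL_n}$ is a closed immersion, \cite[\S 21.2]{SW}, \cite[\S 4]{AGLR}. It carries Schubert cells of the generic fibre into Schubert cells, so we get a closed immersion $X^\diamondsuit\hookrightarrow\Gr_{\GL_n}$ as above. As $X$ is flat, the generic fibre is dense in $|X^\diamondsuit|$, \cite[\S 4]{Lou}, \cite[\S 2]{AGLR}. Hence the closed immersion factors through $\Gr_\calG$. \qed

\medskip

Some natural questions remain.

\begin{question}
\begin{enumerate}
\item[{\rm (i)}] Which closed subsets of the Witt vector affine Grassmannian occur as special fibres in Theorem \ref{thm:closure}? For a minuscule cell, one gets the admissible locus, \cite{AGLR}. Can the model attached to a plane curve by Example \ref{ex:Gauss} be described in terms of its equation?
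\item[{\rm (ii)}] When is the generic fibre of $\Isog_a(M)$ dense? Equivalently, which isogenies of $F$-crystals lift to characteristic $0$ within a given family?
\item[{\rm (iii)}] Do the formal schemes of Theorem \ref{thm:isog} have a moduli interpretation on all $p$-complete rings, for a suitable choice of finite type structure?
\end{enumerate}
\end{question}

\end{document}
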